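\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\def\proof{\noindent{\bf Proof.}\hspace{1mm} }
\def\qed{\hfill$\Box$\medbreak}
\newcommand{\mm}{{\mathfrak M}}
\newcommand{\lone}{L_{\omega_1\omega}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\se}{\subseteq}

\title{Large Models Below the Continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shelah conjectured that every sentence of $\lone$ with a model of
cardinality $\aleph_{\omega_1}$ has a model of cardinality
$2^{\aleph_0}$. We introduce {\em descent systems}, families of
colourings by means of which any three points can walk down the alephs
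in finitely many steps. A descent system gives a large model of a
sentence whose models stay bounded in size in all ccc extensions. We
show that descent systems can be forced without collapsing cardinals.
It follows that the conjecture is independent of ZFC. It can fail even
if $\aleph_{\omega_1}$ is replaced by any larger cardinal below the first
fixed point of the aleph function.
\end{abstract}

\section{Introduction}

Background on the logic $\lone$ can be found in \cite{Ke}, and on forcing
and partition relations in \cite{Je}. By a theorem of Morley \cite{Mo}, a
sentence of $\lone$ with a model of cardinality $\beth_{\omega_1}$ has
models of all infinite cardinalities. One expects much less to be needed
if the aim is only to reach the continuum. For first order logic Shelah
\cite{Sh49} proved in ZFC the two-cardinal theorem
$(\aleph_\omega,\aleph_0)\to(2^{\aleph_0},\aleph_0)$, and for $\lone$ he
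proposed the following (see \cite{Sh49,Sh522,BL}).

\medskip
\noindent{\bf Shelah's Conjecture.} {\em If a sentence of $\lone$ has a
model of cardinality $\aleph_{\omega_1}$, then it has a model of
cardinality $2^{\aleph_0}$.}
\medskip

The main facts known about the conjecture are these:

\begin{itemize}
\item For each countable $\alpha$ there is a sentence whose largest models
have cardinality $\aleph_\alpha$, and even a complete one \cite{Hj}. So
$\aleph_{\omega_1}$ cannot be lowered.

\item If $2^{\aleph_0}\le\aleph_{\omega_1}$, the conjecture holds by the
L\"owenheim--Skolem Theorem.

\item Shelah \cite{Sh522} used a rank to define a cardinal
$\lambda_{\omega_1}(\aleph_0)$ between $\aleph_{\omega_1}$ and
$\beth_{\omega_1}$. A sentence with a model of that size has a model of
size continuum, and ccc forcing does not change the cardinal. Hence the
conjecture holds in all ccc extensions of a model of GCH.

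\item Baldwin and Laskowski \cite{BL} gave a general Henkin construction
of models of size continuum, which covers this theorem and several others.
\end{itemize}

To the best of our knowledge it has remained open whether the conjecture is
a theorem of ZFC. We prove that it is not. No large cardinals are used.

\begin{theorem}\label{main}
Assume GCH, and let $\lambda$ be an infinite cardinal below the first fixed
point of the aleph function, for example $\lambda=\aleph_{\omega_1}$. There
is a cofinality preserving forcing extension in which Martin's Axiom holds,
$2^{\aleph_0}>\lambda$, and some sentence of $\lone$ has a model of
cardinality $\lambda$ but no model of cardinality $2^{\aleph_0}$.
\end{theorem}

Our argument has a parallel in the treatment of cardinality quantifiers by Shelah
and V\"a\"an\"anen \cite{SV}. They attach to each {\em identity}, that is,
to each finite pattern of equalities between colours, a sentence saying that
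a colouring omits the pattern. Questions about models then become questions
about which patterns one colouring can omit. In their argument a nonstandard
natural number forces a model to omit infinitely many patterns at once. We
work in a logic which can keep the natural numbers
standard, so that the pattern to be omitted may vary from place to place.
The patterns that matter for the continuum are obtained by duplicating
points repeatedly, and by \cite{Sh49} none of them can be omitted outright
on $\aleph_\omega$. We shall let every triple of points name a number $n$,
and omit $n$ successive duplications starting from that triple.

The rank of Section 2 and its behaviour under ccc forcing are variants of
ideas from \cite{Sh522}. The forcing of Section 4 has one support for each
size, as in Baumgartner's construction of strongly almost disjoint families
\cite{Ba}. Some of the objects it adds are relatives of Zapletal's strongly
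almost disjoint functions \cite{Za}. The new ingredients are the descent
systems, which keep the number of points at three, and the way the forcing
passes singular cardinals. All of the proof of Theorem~\ref{main} is given
below, apart from textbook results.

\section{Duplication Rank}

In this section $\mm$ is a structure for a countable vocabulary with a
distinguished unary predicate $P$, the set of {\em parameters}. For
$v\se M$ we write $\cl(v)$ for the substructure generated by $v\cup P$.

\begin{definition}
For finite $w\se M$ we define $\rk(w)\ge n$ by induction on $n<\omega$.
\begin{enumerate}
\item $\rk(w)\ge 0$ always holds.
\item $\rk(w)\ge n+1$ means the following. Whenever $a\in w$, $\phi$ is
quantifier free, $\vec b$ is a tuple from $(w\setminus\{a\})\cup P$ and
$\mm\models\phi(a,\vec b)$, there is $a'\in M\setminus w$ such that
$\mm\models\phi(a',\vec b)$ and $\rk(w\cup\{a'\})\ge n$.
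\end{enumerate}
We call $\mm$ {\em stiff} if for every three-element set $w\se M$ there is
$n$ such that $\rk(w)\ge n$ fails.
\end{definition}

By induction on $n$, the relation $\rk(\{x_1,\ldots,x_m\})\ge n$ is defined
by a formula of $\lone$. Hence stiffness is expressed by a sentence of
$\lone$, and in particular it is absolute. The definition will be used in
the following form.

\begin{lemma}\label{dup}
Suppose $\rk(w)\ge n+1$ and $a\in w$. Let $t_1(x),\ldots,t_m(x)$ be terms
with parameters from $\cl(w\setminus\{a\})$ such that each $t_l(a)$ is in
$\cl(w\setminus\{a\})$. Then there is $a'\notin w$ such that
$\rk(w\cup\{a'\})\ge n$ and $t_l(a')=t_l(a)$ for all $l$.
\end{lemma}

\proof The parameters of the $t_l$ and the values $t_l(a)$ are values of
terms at elements of $(w\setminus\{a\})\cup P$. So
$\bigwedge_l t_l(x)=t_l(a)$ can be written as a formula $\phi(x,\vec b)$ of
the kind allowed in the definition. \qed

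Stiff structures cannot be too large, and ccc forcing does not change the
bound. We use the Erd\H{o}s--Rado Theorem in the form
$\beth_{k-1}(\rho)^+\to(\rho^+)^k_\rho$.

\begin{proposition}\label{ccc}
Let $\nu$ be an infinite cardinal and $\mu=\beth_{\omega+2}(\nu)^+$. In any
ccc extension, a stiff structure with at most $\nu$ parameters has
cardinality less than $\mu$.
\end{proposition}

\proof Suppose not. Passing below a condition, we may assume it is forced
that $\dot\mm$ is stiff, has at most $\nu$ parameters, and has $\mu$ as a
subset of its universe. For each $w\in[\mu]^3$ choose $n(w)$ such that some
condition forces the failure of $\rk(w)\ge n(w)$. There is $H\se\mu$ of
cardinality $\beth_\omega(\nu)$ such that $n(w)$ has a constant value $n$ on
$[H]^3$. Let $k=n+3$. We prove by induction on $m\le n$:
\begin{quote}
For every $\rho<\beth_\omega(\nu)$ there is $K\se H$ in the ground model,
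with $|K|\ge\rho$, such that it is forced that $\rk(w)\ge m$ for all $w\se K$
with $|w|\le k-m$.
\end{quote}
The case $m=n$ contradicts the choice of $n$, and the case $m=0$ is trivial.

Suppose the statement holds for $m<n$, and let $\rho>\nu$. Take $K$ as in the
statement, of cardinality $\beth_{k-1}(\rho)^+$. In the extension, for finite
$v\se K$, let $D(v)$ be the union of all finite sets of the form
$\{y\in K:\mm\models\phi(y,\vec b)\}$, where $\phi$ is quantifier free and
$\vec b$ is from $v\cup P$. Then $|D(v)|\le\nu$. By the ccc there is a
function $F$ in the ground model such that $|F(v)|\le\nu$ and
$D(v)\se F(v)$ is forced. We may assume that $F$ is monotone.

We now find a free set for $F$, as in \cite{EH}. Colour each $k$-element
set $w\se K$ by the set of positions of those $a\in w$ for which
$a\in F(w\setminus\{a\})$. Let $K'$ be homogeneous of order type $\rho^+$.
Its colour is empty. Otherwise we could fix $k-1$ elements of $K'$ so that
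$\rho>\nu$ elements fit into a position belonging to the colour, and all of
them would be in one set $F(v)$. By monotonicity,
$a\notin F(w\setminus\{a\})$ whenever $a\in w\se K'$ and $|w|\le k$.

In the extension, suppose $a\in w\se K'$, $|w|\le k-m-1$, and
$\phi(a,\vec b)$ holds, where $\vec b$ is from $(w\setminus\{a\})\cup P$. As
$a\notin D(w\setminus\{a\})$, infinitely many $a'\in K$ satisfy
$\phi(a',\vec b)$. Choose one outside $w$. Then $\rk(w\cup\{a'\})\ge m$ by
the choice of $K$. Thus $\rk(w)\ge m+1$, and $K'$ is as required. \qed

\section{A structure which is large and stiff}

Throughout this section and the next, $\ep<\tau$ are successor ordinals with
$|\tau|\le\aleph_\ep$, and $\lambda=\omega_\tau$. The case $\ep=1$,
$\tau=\omega_1+1$ is enough for Shelah's Conjecture. The successor ordinals
in the interval $[\ep,\tau]$ are called {\em scales}, and $\eta,\theta$
always denote scales. If $\theta>\ep$, a statement holds {\em for almost
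all} $\eta<\theta$ when it holds on a nonempty final segment of the scales
below $\theta$. We write $xy$ for the pair $\{x,y\}$.

The classical way to go down from $\aleph_{\xi+1}$ to $\aleph_\xi$ is to
spend one point on enumerating the predecessors of that point \cite{Ku}.
Along a long descent this uses up more and more points. In the next
definition the colour of a pair is reduced by using a third point as a key,
and the result is again controlled by colours of pairs.

\begin{definition}
An {\em $(\ep,\tau)$-descent system} consists of functions
$c_\theta:[\lambda]^2\to\omega_\theta$ and, for $\eta<\theta$, partial
functions $f_{\theta\eta}:\lambda\times\omega_\theta\to\omega_\eta$, with the
following properties.
\begin{enumerate}
\item[(D1)] $c_\tau$ is one-to-one.

\item[(D2)] If $\theta>\ep$, $x\in\lambda$ and $t\in[\lambda]^2$, then
$f_{\theta\eta}(x,c_\theta(t))$ is defined for almost all $\eta<\theta$.

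\item[(D3)] For $\eta<\theta$ and distinct $a,a',b,b'\in\lambda$ there is a
set $O_{\theta\eta}(a,a',b,b')\se\lambda$ of cardinality at most
$\aleph_\ep$ such that for every $x\notin\{a,a',b,b'\}$ with
\[c_\eta(xa)=c_\eta(xa')\quad\mbox{and}\quad c_\eta(xb)=c_\eta(xb')\]
we have:
\begin{enumerate}
\item[(a)] if $f_{\theta\eta}(x,c_\theta(ab))$ is defined, it belongs to
$O_{\theta\eta}(a,a',b,b')$;
\item[(b)] if $f_{\theta\eta}(b,c_\theta(xa))$ and
$f_{\theta\eta}(b',c_\theta(xa))$ are defined and equal, then $c_\theta(xa)$
belongs to $O_{\theta\eta}(a,a',b,b')$.
\end{enumerate}
\end{enumerate}
\end{definition}

\begin{proposition}\label{stiff}
If there is an $(\ep,\tau)$-descent system, then there is a stiff structure
with universe $\omega_\tau$ and parameter set $\omega_\ep$.
\end{proposition}

\proof Let $P=\omega_\ep$ and code the scales by elements of $P$. The
structure $\mm$ has four functions:
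\begin{itemize}
\item $(\theta,x,y)\mapsto c_\theta(xy)$;
\item $(\theta,\eta,x,\gamma)\mapsto f_{\theta\eta}(x,\gamma)$, with the value
$\omega_\eta$ where $f_{\theta\eta}$ is undefined;
\item a function which, for fixed $\theta,\eta,a,a',b,b'$, maps $P$ onto a
set containing $O_{\theta\eta}(a,a',b,b')$;
\item a function which recovers $x$ from $c_\tau(xy)$ and $y$.
\end{itemize}
At arguments not of the intended form they take the value $0$. Note that
$O_{\theta\eta}(a,a',b,b')\se\cl(\{a,a',b,b'\})$.

Fix distinct $a_0,a_1,a_2\in\lambda$. Below, $k,l,m$ always stand for
$0,1,2$ in some order. Call a finite set $w\supseteq\{a_0,a_1,a_2\}$
{\em $\eta$-pinned} if
\[c_\eta(a_la_m)\in\cl(w\setminus\{a_l\})\quad\mbox{for all }l\ne m.\]
A finite superset of an $\eta$-pinned set is $\eta$-pinned. Call $\eta$ a
{\em step from} $\theta$ if $\eta<\theta$ and
$f_{\theta\eta}(a_k,c_\theta(a_la_m))$ is defined for all three $k$.

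\medskip\noindent{\em Claim.} Suppose $\eta$ is a step from $\theta$, $w$ is
$\eta$-pinned and $\rk(w)\ge n+6$. Then there is a $\theta$-pinned
$w''\supseteq w$ with $\rk(w'')\ge n$.
\medskip

Apply Lemma~\ref{dup} to $a_0$, $a_1$ and $a_2$ in turn. We get
$w'=w\cup\{a_0',a_1',a_2'\}$, with three new elements, such that
$\rk(w')\ge n+3$ and $c_\eta(a_l'a_m)=c_\eta(a_la_m)$ for all $l\ne m$. By
(D3)(a) with $x=a_k$,
\[f_{\theta\eta}(a_k,c_\theta(a_la_m))\in
O_{\theta\eta}(a_l,a_l',a_m,a_m')\se\cl(w'\setminus\{a_k\}).\]
So we may apply Lemma~\ref{dup} to $a_0$, $a_1$ and $a_2$ once more, now
preserving these values as well. We get $w''=w'\cup\{a_0'',a_1'',a_2''\}$,
with three new elements, such that $\rk(w'')\ge n$ and
\[c_\eta(a_k''a_l)=c_\eta(a_ka_l),\qquad
f_{\theta\eta}(a_k'',c_\theta(a_la_m))=f_{\theta\eta}(a_k,c_\theta(a_la_m))\]
for all choices of $k,l,m$. Both sides of the second equation are defined,
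since the right side is and defined values are below $\omega_\eta$. By (D3)(b)
with $x=a_l$,
\[c_\theta(a_la_m)\in O_{\theta\eta}(a_m,a_m'',a_k,a_k'')
\se\cl(w''\setminus\{a_l\}).\]
Thus $w''$ is $\theta$-pinned, and the Claim is proved.

By (D2) there is a step from every $\theta>\ep$. As the ordinals are well
founded, there are $\tau=\theta_0>\theta_1>\ldots>\theta_r=\ep$ such that
each $\theta_{s+1}$ is a step from $\theta_s$. The set $\{a_0,a_1,a_2\}$ is
$\ep$-pinned, because $c_\ep$ takes its values in $P$. Suppose its rank is at
least $6r+1$. Using the Claim $r$ times we get a $\tau$-pinned $w$ with
$\rk(w)\ge1$. Then $c_\tau(a_0a_1)$, and hence $a_0$, is in
$\cl(w\setminus\{a_0\})$. This contradicts Lemma~\ref{dup} for the term $x$.
\qed

\section{A forcing which adds a descent system}

In this section we assume
\begin{equation}\label{gch}
\aleph_j^{\aleph_{j-1}}=\aleph_j\quad\mbox{for all scales }j>\ep.
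\end{equation}
The scales below $\tau$ are also called {\em levels}, and $i$ always denotes a
level. Fix a one-to-one function $\#:[\lambda]^2\to\lambda$.

A condition has one approximation of size $\aleph_i$ for each level $i$. At
level $i$ a pair does not yet have a colour of scale $\theta$, but a list of
candidates for it. At lower levels the lists get shorter and the
approximations to $f_{\theta\eta}$ lose some of their values.

\begin{definition}\label{cond}
A condition $p\in\PP(\ep,\tau)$ consists of the following data, for each
level $i$.
\begin{enumerate}
\item[(C1)] A set $S_i\se\lambda$ with $|S_i|\le\aleph_i$. These sets
increase with $i$.

\item[(C2)] For $\theta>i$ and $t\in[S_i]^2$, a {\em list}
$L_i^\theta(t)\se\omega_\theta$. It has cardinality $\aleph_i$ if
$\theta<\tau$, and $L_i^\tau(t)=\{\#t\}$. We require
$L_i^\theta(t)\se L_{i'}^\theta(t)$ for $i<i'<\theta$. We put
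\[\Gamma_i^\theta=\bigcup\{L_i^\theta(t):t\in[S_i]^2\}.\]

\item[(C3)] For $\eta\le i<\theta$, a partial function
$F_i^{\theta\eta}:S_i\times\Gamma_i^\theta\to\omega_\eta$. We require
$F_i^{\theta\eta}\se F_{i'}^{\theta\eta}$ for $i<i'<\theta$.
\end{enumerate}
In addition we require:
\begin{enumerate}
\item[(C4)] If $i<\theta$ and $(b,\gamma)\in S_i\times\Gamma_i^\theta$, then
$F_\eta^{\theta\eta}(b,\gamma)$ is defined for almost all $\eta<\theta$.
\end{enumerate}
\end{definition}

The order will freeze two kinds of sets derived from a condition. For
$\eta\le i<\theta$ and distinct $b,b'\in S_i$, let
\[E_i^{\theta\eta}(b,b')=\{\gamma:F_i^{\theta\eta}(b,\gamma)\mbox{ and }
F_i^{\theta\eta}(b',\gamma)\mbox{ are defined and equal}\}.\]
Now let $i<\eta<\theta$, and let $u=(a,a',b,b')$ be a tuple of distinct
elements of $S_i$. A point $x\in S_i$ not in $u$ is {\em linked} to $u$ (at
level $i$ and scale $\eta$) if
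\[L_i^\eta(xa)\cap L_i^\eta(xa')\ne\emptyset\quad\mbox{and}\quad
L_i^\eta(xb)\cap L_i^\eta(xb')\ne\emptyset.\]
The {\em contribution} of such an $x$ is the set
\[\{F_\eta^{\theta\eta}(x,\gamma):\gamma\in L_i^\theta(ab),\mbox{ value
defined}\}\ \cup\ \bigl(L_i^\theta(xa)\cap E_\eta^{\theta\eta}(b,b')\bigr).\]
Let $O_i^{\theta\eta}(u)$ be the union of the contributions of all $x$ linked
to $u$. We record two immediate facts.

\begin{enumerate}
\item[(F1)] The sets $E_i^{\theta\eta}(b,b')$ and $O_i^{\theta\eta}(u)$ have
cardinality at most $\aleph_i$, and they increase with $i$ as long as they
are defined.

\item[(F2)] Whether $x$ is linked to $u$, and what it contributes, depends
only on the level $i$ lists of pairs from $u\cup\{x\}$ and on the restriction
of $F_\eta^{\theta\eta}$ to $S_i\times\Gamma_i^\theta$. In particular it
depends only on levels $\ge i$.
\end{enumerate}

When several conditions are in play we write $S_i(p)$, $\Gamma_i^\theta(p)$,
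and so on.

\begin{definition}
A condition $q$ {\em extends $p$ at level $i$} if
\begin{enumerate}
\item[(E1)] $S_i(p)\se S_i(q)$, and pairs from $S_i(p)$ have the same level
$i$ lists in $q$ as in $p$;
\item[(E2)] the restriction of $F_i^{\theta\eta}(q)$ to
$S_i(p)\times\Gamma_i^\theta(p)$ is $F_i^{\theta\eta}(p)$;
\item[(E3)] for arguments from $S_i(p)$, the sets $E_i^{\theta\eta}(b,b')$ and
$O_i^{\theta\eta}(u)$ are the same in $q$ as in $p$.
\end{enumerate}
We write $q\le p$ if $q$ extends $p$ at every level. For a level $j$ we write
$q\le_jp$ if $q\le p$ and $q$ has the same data as $p$ at all levels below
$j$.
\end{definition}

Thus $\le_\ep$ is just $\le$.

\begin{lemma}\label{closed}
Let $j$ be a level. Every $\le_j$-decreasing sequence of length less than
$\aleph_{j+1}$ has a $\le_j$-lower bound.
\end{lemma}

\proof Take the union at each level. Only levels $\ge j$ grow, so the bounds
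on sizes are kept. An instance of (C4) concerns a pair $(b,\gamma)$ which
occurs in some member of the sequence. It holds there, and so it holds in the
union. Clauses (E1) and (E2) are clear. By these clauses and (F2), an element
of a set $E_i^{\theta\eta}(b,b')$ or $O_i^{\theta\eta}(u)$ of the union
belongs to the corresponding set of some member. This gives (E3). \qed

\begin{lemma}\label{mix}
Let $j$ be a level, and suppose $r$ extends $p$ at all levels $\ge j$. Let
$p*r$ have the data of $p$ at levels $<j$ and those of $r$ at levels $\ge j$.
Then $p*r$ is a condition and $p*r\le_jp$.
\end{lemma}

\proof The inclusions required in (C1)--(C3) between a level below $j$ and a
level $\ge j$ pass through level $j$ of $p$. For $\theta\le j$, clause (C4)
holds as in $p$. For $\theta>j$ it holds as in $r$, since every pair
$(b,\gamma)$ from a lower level occurs at level $j$, and only scales
$\eta\ge j$ matter. Clauses (E1) and (E2) hold at every level. By (F2), clause
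(E3) holds at levels $\ge j$ because it does for $r$, and at levels $<j$
because there are no new points there. \qed

For a scale $j>\ep$, let $S_{<j}$ be the union of the $S_i$ for $i<j$, and let
$\Gamma^\theta_{<j}$ be the union of the $\Gamma_i^\theta$ for
$i<\min(j,\theta)$. Since there are at most $\aleph_\ep$ scales, all the data
at levels below $j$ have total size at most $\aleph_{j-1}$. The next lemma is
the heart of the construction.

\begin{lemma}\label{amalgam}
Let $j>\ep$ be a scale. Suppose $p$ and $q$ have the same data at all levels
$\ge j$, and the following hold for all $i<j$ and $\theta>i$.
\begin{enumerate}
\item[(A1)] $S_i(p)\cap S_{<j}(q)=S_i(q)\cap S_{<j}(p)$ and
$\Gamma_i^\theta(p)\cap\Gamma^\theta_{<j}(q)=
\Gamma_i^\theta(q)\cap\Gamma^\theta_{<j}(p)$.

\item[(A2)] $L_i^\theta$, $F_i^{\theta\eta}$, $E_i^{\theta\eta}$ and
$O_i^{\theta\eta}$ are the same in $p$ and $q$ at arguments which belong to
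level $i$ of both. For $F_i^{\theta\eta}$ this includes being undefined.

\item[(A3)] If $\theta\le j$ and $S_{<j}(p)\cap S_{<j}(q)\ne\emptyset$, then
$\Gamma_i^\theta(p)=\Gamma_i^\theta(q)$.
\end{enumerate}
Then $p$ and $q$ have a common extension.
\end{lemma}

\proof We build $r\le p,q$. At levels $\ge j$ it is the same as $p$ and $q$.
For $i<j$ let $S_i=S_i(p)\cup S_i(q)$. A pair $t\se S_i$ is {\em old} if it is
contained in $S_i(p)$ or in $S_i(q)$, and {\em new} otherwise. By (A1) this
does not depend on the level $i<j$ at which $t$ is considered. Old pairs keep
their lists, which is unambiguous by (A2).

\medskip\noindent{\em Lists of new pairs.} Let $\ep<\theta<\tau$ and
$k=\min(j,\theta)$. For a new pair $t$ put $R(t)=L_j^\theta(t)$ if $j<\theta$,
and $R(t)=\omega_\theta$ otherwise. In both cases $|R(t)|=\aleph_k$. At most
$\aleph_{k-1}$ new pairs occur at levels below $k$, and
$\Gamma^\theta_{<j}(p)\cup\Gamma^\theta_{<j}(q)$ has size at most
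$\aleph_{k-1}$. So for these pairs we can choose sets $R'(t)\se R(t)$ of size
$\aleph_{k-1}$ which are disjoint from each other and from
$\Gamma^\theta_{<j}(p)\cup\Gamma^\theta_{<j}(q)$. Enumerate $R'(t)$ in order
type $\omega_{k-1}$. For $i<k$ with $t\se S_i$, let $L_i^\theta(t)$ consist of
its first $\omega_i$ elements. For $\theta=\tau$ the list is $\{\#t\}$, which
is also disjoint from $\Gamma^\tau_{<j}(p)\cup\Gamma^\tau_{<j}(q)$. Now (C1)
and (C2) hold, and
\begin{equation}\label{fresh}
\mbox{at a level $i<j$, the list of a new pair meets no other list of that
scale.}
\end{equation}

\noindent{\em The partial functions.} For $i<j$ call
$(b,\gamma)\in S_i\times\Gamma_i^\theta$ {\em old} if it lies in
$S_i(p)\times\Gamma_i^\theta(p)$ or in $S_i(q)\times\Gamma_i^\theta(q)$, and
{\em new} otherwise. By (A1) and the choice of the new lists, this again does
not depend on $i$. On old arguments $F_i^{\theta\eta}$ is taken from $p$ or
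$q$. On new arguments there are two cases.
\begin{itemize}
\item If $\theta>j$, we leave $F_i^{\theta\eta}$ undefined.
\item If $\theta\le j$, fix for each $\eta<\theta$ a one-to-one function
$h_\eta:S_\eta\to\omega_\eta$. For $\eta\le i<\theta$ put
$F_i^{\theta\eta}(b,\gamma)=h_\eta(b)$ if
$(b,\gamma)\in S_\eta\times\Gamma_\eta^\theta$, and leave it undefined
otherwise.
\end{itemize}
Clause (C3) holds. Consider (C4). If $\theta>j$, every $(b,\gamma)$ from a
lower level lies in $S_j\times\Gamma_j^\theta$, so (C4) is inherited from the
levels $\ge j$. If $\theta\le j$, it is inherited from $p$ or $q$ for old
arguments. For a new argument at level $i$ it holds with all scales
$\eta\in[i,\theta)$. Thus $r$ is a condition, and it satisfies (E1) and (E2)
with respect to both $p$ and $q$.

\medskip\noindent{\em Freezing.} By symmetry it is enough to check (E3) with
respect to $p$, and only levels $i<j$ need attention.

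Let $b,b'\in S_i(p)$ be distinct and let $\gamma\in E_i^{\theta\eta}(b,b')$ in
$r$. By (E2) it suffices to show that $\gamma\in\Gamma_i^\theta(p)$. Suppose
not. Then each of $(b,\gamma)$ and $(b',\gamma)$ is new or comes from $q$.
They are not both new, since $h_\eta$ is one-to-one. If both come from $q$,
then $\gamma\in E_i^{\theta\eta}(b,b')$ in $q$, hence in $p$ by (A2), so
$\gamma\in\Gamma_i^\theta(p)$ after all. Finally suppose one is new and the
other comes from $q$. The new one has a value, so $\theta\le j$. The other one
shows that $S_{<j}(p)$ meets $S_{<j}(q)$ and that
$\gamma\in\Gamma_i^\theta(q)$. This contradicts (A3).

Next let $u$ be from $S_i(p)$, and let $x$ be linked to $u$ in $r$. If
$x\in S_i(p)$, then by (F2) it makes the same contribution in $r$ as in $p$.
Suppose $x\notin S_i(p)$. By (\ref{fresh}), all four pairs consisting of $x$
and a point of $u$ are old. Hence $x$ and all points of $u$ are in $S_i(q)$.
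By (F2) the contribution of $x$ is contained in the set $O_i^{\theta\eta}(u)$
of $q$, which by (A2) is that of $p$. \qed

\begin{lemma}\label{dense}
For every $x\in\lambda$, the conditions with $x\in S_\ep$ are dense.
\end{lemma}

\proof Suppose $x\notin S_\ep(p)$. Let $j$ be the least level with
$x\in S_j(p)$, or $j=\tau$ if there is none. Let $q$ agree with $p$ at levels
$\ge j$, and let $S_i(q)=\{x\}$ for $i<j$, so that $q$ has no other data at
these levels. Then $q$ is a condition, and Lemma~\ref{amalgam} applies to $p$
and $q$. \qed

\begin{lemma}\label{cover}
Let $j$ be a level, $p$ a condition and $\dot\alpha$ a name for an ordinal.
There are $q\le_jp$ and a set $X$ with $|X|\le\aleph_j$ such that $q$ forces
$\dot\alpha\in X$.
\end{lemma}

\proof This is trivial for $j=\ep$, so let $j>\ep$ and suppose the lemma fails.
For $\xi<\omega_{j+1}$ we choose a $\le_j$-decreasing sequence of conditions
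$q_\xi$, starting with $q_0=p$, and conditions $r_\xi\le q_\xi$ which decide
$\dot\alpha$ in pairwise different ways. Given $q_\xi$, the condition $r_\xi$
exists because at most $\aleph_j$ values have been used. We then let
$q_{\xi+1}=q_\xi*r_\xi$ as in Lemma~\ref{mix}. At limits we use
Lemma~\ref{closed}. Note that if $\xi<\xi'$, then $r_{\xi'}$ extends $r_\xi$
at all levels $\ge j$.

Let $Z_\xi$ be the disjoint union of $S_{<j}(r_\xi)$ and the sets
$\Gamma^\theta_{<j}(r_\xi)$. It has size at most $\aleph_{j-1}$. By
(\ref{gch}) there is a set $A$ of $\aleph_{j+1}$ indices such that the
$Z_\xi$, $\xi\in A$, form a $\Delta$-system, with root $Z$ say. For arguments
from $Z$, the sets $L_j^\theta(t)$, $E_j^{\theta\eta}(b,b')$ and
$O_j^{\theta\eta}(u)$ are the same in all $r_\xi$ with $\xi\in A$, since they
are already fixed in the first one. For $i<j$ and such arguments we have in
each $r_\xi$:
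\begin{itemize}
\item $L_i^\theta(t)\se L_j^\theta(t)$ and
$E_i^{\theta\eta}(b,b')\se E_j^{\theta\eta}(b,b')$, if $\theta>j$;
\item $L_i^\theta(t)$, $E_i^{\theta\eta}(b,b')$ and $\Gamma_i^\theta$ are
subsets of $\omega_j$, if $\theta\le j$;
\item the values of $F_i^{\theta\eta}$ are in $\omega_j$;
\item $O_i^{\theta\eta}(u)\se O_j^{\theta\eta}(u)$, if $\eta>j$;
\item $O_i^{\theta\eta}(u)\se\omega_j\cup E_j^{\theta\eta}(b,b')$, if
$\eta\le j<\theta$ and $u=(a,a',b,b')$;
\item $O_i^{\theta\eta}(u)\se\omega_j$, if $\theta\le j$.
\end{itemize}
Thus each of these objects is a subset, of size at most $\aleph_{j-1}$, of a
set of size at most $\aleph_j$ which does not depend on $\xi\in A$. There are
at most $\aleph_{j-1}$ of them. By (\ref{gch}) we find $\xi<\xi'$ in $A$ such
that $r_\xi$ and $r_{\xi'}$ agree on all of them, and also on which elements
of $Z$ lie in which $S_i$ and $\Gamma_i^\theta$ for $i<j$.

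By Lemma~\ref{mix}, $r_\xi*r_{\xi'}$ extends $r_\xi$ and has the same data and
derived sets as $r_\xi$ at levels $<j$. So $r_\xi*r_{\xi'}$ and $r_{\xi'}$
satisfy the assumptions of Lemma~\ref{amalgam}. Hence $r_\xi$ and $r_{\xi'}$
are compatible, a contradiction. \qed

\begin{proposition}\label{force}
Assume (\ref{gch}). Forcing with $\PP(\ep,\tau)$ preserves cofinalities, adds
no sequences of ordinals of length $\omega_\ep$, and adds an
$(\ep,\tau)$-descent system.
\end{proposition}

\proof The second assertion is Lemma~\ref{closed} for $j=\ep$. Suppose a
regular cardinal $\rho$ gets cofinality $\nu<\rho$. Then $\nu$ is regular in
the ground model and $\nu>\aleph_\ep$. By (\ref{gch}) the forcing has size at
most $\lambda$, so $\nu<\lambda$. Limit cardinals between $\aleph_\ep$ and
$\lambda$ are singular, as $|\tau|\le\aleph_\ep$. Hence $\nu=\aleph_j$ for a
level $j$. By Lemmas~\ref{closed} and~\ref{cover}, the range of any function
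from $\omega_j$ to $\rho$ in the extension is covered by a ground model set of
size $\aleph_j<\rho$. This is a contradiction.

Let $G$ be generic. By Lemma~\ref{dense}, every finite subset of $\lambda$ is
contained in $S_\ep(p)$ for some $p\in G$. Let $c_\ep$ be constantly $0$. For
$\theta>\ep$ put
\[c_\theta(t)=\min L_\ep^\theta(t),\qquad
f_{\theta\eta}=\bigcup_{p\in G}F_\eta^{\theta\eta}(p),\]
where the list is taken from any $p\in G$ with $t\se S_\ep(p)$. By (E2),
$f_{\theta\eta}$ is a partial function whose restriction to
$S_\eta(p)\times\Gamma_\eta^\theta(p)$ is $F_\eta^{\theta\eta}(p)$ for each
$p\in G$. Clause (D1) holds since $c_\tau=\#$, and (D2) follows from (C4).

For (D3), let $u=(a,a',b,b')$ be from $S_\ep(p)$, where $p\in G$. Working in
$p$, put
\[O_{\theta\eta}(u)=\left\{\begin{array}{ll}
O_\ep^{\theta\eta}(u),&\mbox{if }\eta>\ep,\\[1mm]
\omega_\ep\cup E_\ep^{\theta\ep}(b,b'),&\mbox{if }\eta=\ep.
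\end{array}\right.\]
This set has size at most $\aleph_\ep$. Given $x$ as in (D3), take $q\le p$ in
$G$ with $x\in S_\ep(q)$. If $\eta>\ep$, then $x$ is linked to $u$ in $q$ at
level $\ep$, and the ordinals mentioned in (a) and (b) belong to its
contribution. If $\eta=\ep$, the ordinal in (a) is below $\omega_\ep$, and the
one in (b) is in the set $E_\ep^{\theta\ep}(b,b')$ of $q$. In both cases (E3)
puts them into $O_{\theta\eta}(u)$. \qed

\section{A sentence which has no model of size continuum}

Let $\ep_0=1$ and $\ep_{k+1}=\omega_{\ep_k}+1$. Then
$|\ep_{k+1}|=\aleph_{\ep_k}$, and the supremum of the cardinals
$\aleph_{\ep_k}$ is the first fixed point of the aleph function. In particular
$\aleph_{\ep_1}=\aleph_{\omega_1+1}$.

\begin{definition}
For $k\ge1$ the sentence $\psi_k$ of $\lone$ has unary predicates
$P_0,\ldots,P_k$, unary function symbols $g_n$, $n<\omega$, and $k$ disjoint
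copies of the four function symbols used in Proposition~\ref{stiff}. It is the
conjunction of the following:
\begin{enumerate}
\item $P_0\se P_1\se\ldots\se P_k$, and $P_k$ is the universe.
\item For all $x,y\in P_0$ we have $\bigvee_n(g_n(x)=y\vee g_n(y)=x)$.
\item For each $l<k$, the set $P_{l+1}$ is closed under the $l$-th copy of the
functions, and with them it forms a stiff structure with parameter set $P_l$.
\end{enumerate}
\end{definition}

Clause 2 can be satisfied on $\omega_1$, and it implies $|P_0|\le\aleph_1$.
Indeed, given $Y\se P_0$ of size $\aleph_1$, in a larger $P_0$ we could choose
$x$ different from all $g_n(y)$ with $y\in Y$, and then $y\in Y$ different from
all $g_n(x)$.

\medskip
\noindent{\bf Proof of Theorem~\ref{main}.} Choose $k\ge1$ with
$\lambda\le\aleph_{\ep_k}$. Force successively with
\[\PP(\ep_{k-1},\ep_k),\ \PP(\ep_{k-2},\ep_{k-1}),\ \ldots,\
\PP(\ep_0,\ep_1),\]
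each defined in the model obtained so far. The forcing $\PP(\ep_l,\ep_{l+1})$
adds no sequences of length $\omega_{\ep_l}$, so (\ref{gch}) remains true for
the forcings which follow it. By Proposition~\ref{force}, the resulting model
$W$ has the same cofinalities as the ground model, and it contains an
$(\ep_l,\ep_{l+1})$-descent system for every $l<k$. By
Proposition~\ref{stiff}, $\psi_k$ has a model in $W$ with
$P_l=\omega_{\ep_l}$ for all $l\le k$.

In $W$ let $\mu_0=\aleph_1$ and $\mu_{l+1}=\beth_{\omega+2}(\mu_l)^+$. Since
GCH still holds at all large enough cardinals, there is a ccc extension $W'$ of
$W$ in which Martin's Axiom holds and $2^{\aleph_0}>\max(\mu_k,\lambda)$. By
Proposition~\ref{ccc} and induction on $l$, every model of $\psi_k$ in $W'$
satisfies $|P_l|\le\mu_l$. So $\psi_k$ has no model of cardinality
$2^{\aleph_0}$ in $W'$. On the other hand, the model of cardinality
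$\aleph_{\ep_k}$ from $W$ still satisfies $\psi_k$, by absoluteness. By the
L\"owenheim--Skolem Theorem, $\psi_k$ has a model of cardinality $\lambda$.
\qed

\begin{corollary}
If ZFC is consistent, then Shelah's Conjecture is independent of ZFC.
\end{corollary}

\proof It holds under CH, and it fails for $\psi_1$ in the model of
Theorem~\ref{main} for $\lambda=\aleph_{\omega_1}$. \qed

The conjecture has a counterpart in descriptive set theory. A {\em
$\lambda$-square} is a set $A\times A$ with $|A|=\lambda$, and a {\em perfect
square} is a set $A\times A$ with $A$ perfect and nonempty. Shelah
\cite{Sh522} proved the following under Martin's Axiom, for
$\lambda<2^{\aleph_0}$. If every Borel subset of the plane which contains a
$\lambda$-square contains a perfect square, then every sentence of $\lone$
with a model of cardinality $\lambda$ has a model of cardinality
$2^{\aleph_0}$. Together with Theorem~\ref{main} this gives:

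\begin{corollary}
It is consistent, relative to ZFC, that some Borel subset of the plane contains
an $\aleph_{\omega_1}$-square but no perfect square.
\end{corollary}

Thus the alephs alone do not determine how large a model must be in order to
guarantee one of size continuum. Our argument stops at the first fixed point of
the aleph function, because the scales have to be coded by parameters. We do
not claim that this bound is the true one.

\bigskip
\noindent{\bf Open Question:} Assume GCH. Does the conclusion of
Theorem~\ref{main} hold for every infinite cardinal $\lambda$ below the first
inaccessible?

\end{document}
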